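\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Int}{int}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\numberwithin{equation}{section}

\begin{document}

\title{A pseudoconvex embedding of a Brieskorn sphere in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the small Seifert fibered manifold $\Sigma(2,3,13)$ bounds a contractible Stein domain in $\C^2$. This disproves Gompf's conjecture that no nontrivial Brieskorn homology sphere has a pseudoconvex embedding in $\C^2$. As an application we obtain an exotic pair of contractible $4$--manifolds with Seifert fibered boundary. We also show that $\Sigma(2,3,7)$ has a Liouville filling which is a rational homology ball.
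\end{abstract}

\maketitle

\section{Introduction}

The fillable contact structures on a small Seifert fibered manifold $M(e_0;r_1,r_2,r_3)$ are now known. Wu \cite{Wu} and Ghiggini, Lisca and Stipsicz \cite{GLS} classified the tight structures when $e_0\neq-1,-2$. Ghiggini \cite{Gh} and Tosun \cite{To} treated large families with $e_0=-2$, and the list of fillable structures was completed by Matkovi\v{c} \cite{Ma} and by Cavallo and Matkovi\v{c} \cite{CM1,CM2}. Much less is known about the fillings themselves, and in particular about how small they can be.

This paper concerns the Brieskorn homology spheres, where that question has a well known form. We orient them as links of singularities, so that
\begin{align*}
\Sigma(2,3,6n+1)&=M\bigl(-1;\tfrac12,\tfrac13,\tfrac{n}{6n+1}\bigr),\\
-\Sigma(2,3,6n+1)&=M\bigl(-2;\tfrac12,\tfrac23,\tfrac{5n+1}{6n+1}\bigr).
\end{align*}
Many Brieskorn spheres embed smoothly in $\R^4$, and $\Sigma(2,3,13)$ is one of the classical examples \cite{AK}. An embedding in $\C^2$ is \emph{pseudoconvex} if its image bounds a Stein domain. Gompf \cite{Go13} conjectured that no Brieskorn sphere other than $S^3$ has a pseudoconvex embedding in $\C^2$, with either orientation.

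A homology sphere in $\C^2$ bounds a homology ball. The contact structure on the boundary of a Stein homology ball has $\theta=-2$, where $\theta=c_1^2-2\chi-3\sigma$ is the invariant of \cite{Go98}. Tosun's classification \cite{To} shows that every tight structure on $-\Sigma(2,3,6n+1)$ has $\theta=2$, which proves the conjecture for these manifolds; see \cite{MT18}. Alfieri, Cavallo and Matkovi\v{c} \cite{ACM} recently excluded symplectic rational homology ball fillings for the reversed orientation of every Brieskorn sphere with three singular fibers. They did the same for the Milnor fillable structure on most Brieskorn spheres with the standard orientation, but left $\Sigma(2,3,6n+1)$ undecided.

Mark and Tosun \cite{MT18} showed that $\Sigma(2,3,6n+1)$ has exactly two tight structures, which are conjugate and have $\theta=-2$. They also showed that a Mazur manifold bounded by $\Sigma(2,3,13)$ has no Stein structure. In \cite{MT22} they proved that no positively oriented Brieskorn sphere bounds a rationally convex domain in $\C^2$. Our first result is that the conjecture is nevertheless false.

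\begin{theorem}\label{main}
There is a contractible Stein domain $W\subset\C^2$ whose oriented boundary is $\Sigma(2,3,13)$. In particular, both tight contact structures on $\Sigma(2,3,13)$ have contractible Stein fillings.
\end{theorem}

The Rokhlin invariant prevents $\Sigma(2,3,7)$ from bounding a homology ball. Since the first homology of a Stein domain is generated by that of its boundary, $\Sigma(2,3,7)$ does not bound a Stein rational homology ball either. Our second result shows that the word Stein cannot be dropped here.

\begin{theorem}\label{main1}
Both tight contact structures on $\Sigma(2,3,7)$ have Liouville fillings which are rational homology balls.
\end{theorem}

\begin{remark}
As far as we know, no Brieskorn sphere other than $S^3$ was known to have any symplectic filling with the rational homology of a ball. That $\Sigma(2,3,7)$ bounds a smooth rational homology ball is due to Fintushel and Stern \cite{FS}. We do not know whether any other Brieskorn sphere has a pseudoconvex embedding in $\C^2$.
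\end{remark}

Combining Theorem~\ref{main} with the work of Mark and Tosun, we obtain the following.

\begin{corollary}
The manifold $\Sigma(2,3,13)$ bounds two compact contractible $4$--manifolds which are homeomorphic but not diffeomorphic. Moreover, the contractible Stein domain $W\subset\C^2$ is not diffeomorphic to any rationally convex domain in $\C^2$.
\end{corollary}

\begin{proof}
The domain $W$ and the Mazur manifold of \cite{MT18} are contractible and have the same boundary, so they are homeomorphic \cite{Fr}. The Mazur manifold has no Stein structure with either orientation, so they are not diffeomorphic. Finally, $\Sigma(2,3,13)$ does not bound a rationally convex domain by \cite{MT22}, and $-\Sigma(2,3,13)$ does not bound a Stein homology ball by \cite{To}.
\end{proof}

As in \cite{GV} and \cite{To}, we reach the Brieskorn sphere from a Legendrian section of a torus bundle. Our bundle is zero surgery on the figure eight knot, rather than on a trefoil, and we use two copies of it. Together they bound the Liouville domain of Geiges \cite{Ge} and Mitsumatsu \cite{Mi}, which has disconnected boundary and so is not Stein. The main observation is that after the two copies are summed along their sections, the result has a Stein filling diffeomorphic to $E\times I$, where $E$ is the exterior of the figure eight knot. One more Stein handle produces $W$.

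Several ingredients come from earlier work. Liouville domains built as mapping tori of contact embeddings were introduced by Huang \cite{Hu}, and our embedding is the lift of a derived-from-Anosov map of Smale \cite{Sm}. The sums are those of Avdek \cite{Av}; for pages of open books they go back to \cite{BEV,Ba}. The manifold $E\times I$ and the torus twists of its boundary are the basis of Gompf's infinite order corks \cite{Go17}.

\section{Preliminaries}

We assume familiarity with convex surfaces \cite{Gi} and Stein handlebodies \cite{El,Go98}. Contact structures are cooriented, and they orient the manifolds that carry them. We write $\tau_c$ for the right-handed Dehn twist about a curve $c$.

The \emph{ribbon} of a Legendrian graph $G$ is a compact oriented surface $R$ which retracts onto $G$ and is tangent to the contact planes along $G$. A standard neighborhood $N(G)$ is $R\times[-1,1]$ with its corners rounded. Its boundary is convex with dividing set $\partial R\times\{0\}$. Such a neighborhood is called a \emph{contact handlebody}. We use the following standard criterion; see \cite{HKM}. Suppose a tight handlebody with convex boundary is cut into a ball by disjoint disks, each of which meets the dividing set in two points. Then it is a contact handlebody.

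Let $G_0$ and $G_1$ be disjoint Legendrian graphs in a closed, possibly disconnected, contact manifold $Y$. Let $g\colon R_0\to R_1$ be an orientation preserving diffeomorphism of their ribbons with $g(G_0)=G_1$. The \emph{sum} along $G_0$ and $G_1$ is the contact manifold obtained by removing $N(G_0)$ and $N(G_1)$ and gluing the two boundary components by $(z,t)\mapsto(g(z),-t)$.

\begin{theorem}[Sums along Legendrian graphs \cite{Av}]\label{sum}
The sum is the convex end of a Weinstein cobordism with concave end $Y$. Smoothly, the cobordism is obtained from $Y\times I$ by attaching a copy of $N(G_0)\times I$ along $N(G_0)$ and $N(G_1)$. It has a $1$--handle for each vertex of $G_0$ and a $2$--handle for each edge. In particular, adding an edge to both graphs changes the sum by Legendrian surgery on the knot formed by the two new edges.
\end{theorem}

Suppose that $R_0$ and $R_1$ are pages of open books on two different components of $Y$. Then the complements of the $N(G_i)$ are products. Hence, as a smooth oriented manifold, the sum is the open book whose monodromy is the composition of the two monodromies, the pages being identified by $g$.

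\begin{theorem}[Stein embeddings \cite{Go13}]\label{embed}
Let $W$ be a compact $4$--manifold smoothly embedded in a complex surface. Suppose the induced complex structure is homotopic, through almost complex structures, to a Stein structure on $W$. Then the embedding is smoothly isotopic to one whose image is a Stein domain.
\end{theorem}

Finally, let $E$ be the exterior of a knot $K\subset S^3$. Let $\rho$ be the Dehn twist of $E$ along a boundary parallel torus, in the direction of the longitude with either orientation. The closed $4$--manifold
\begin{equation}\label{roll}
X_K=(E\times_\rho S^1)\cup(\partial E\times D^2)
\end{equation}
is obtained from $S^4$ by surgery on the $2$--knot called the roll spin of $K$ \cite{Li}. The dual circle is a meridian of $K$. Surgery on this circle, with its two framings, gives $S^4$ and the Gluck twist of the roll spin.

\begin{theorem}[Gluck twists of roll spun knots \cite{NS}]\label{gluck}
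If $K$ has unknotting number one, then the Gluck twist of any twist-roll spin of $K$ is diffeomorphic to $S^4$. In particular, both surgeries on a meridian in $X_K$ give $S^4$.
\end{theorem}

\section{Proof of Theorem~\ref{main}}

We begin with a general construction of Stein domains, and then set up the example to which we apply it.

\subsection{Mapping tori of contact embeddings}

Let $M$ be a connected contact handlebody, and let $\phi\colon M\to\Int M$ be a contact embedding which preserves the coorientation. Let $Y_\phi$ be the closed contact manifold obtained from $M\setminus\Int\phi(M)$ by identifying each $z\in\partial M$ with $\phi(z)$. It is the boundary of the mapping torus
\[
W_\phi=M\times[0,1]\big/(z,1)\sim(\phi(z),0),
\]
whose corners we smooth.

\begin{lemma}\label{trace}
The manifold $W_\phi$ has a Stein structure which fills $Y_\phi$.
\end{lemma}

\begin{proof}
Write $M=N(G)$, and let $R$ be the ribbon of $G$. The $1$--handlebody $M\times[0,\frac12]\cong R\times D^2$ has a Stein structure whose boundary is supported by the open book with page $R$ and trivial monodromy. This boundary is the union of standard neighborhoods of two pages, which we identify with $M\times\{0\}$ and $M\times\{\frac12\}$. The core of the second is a copy $G'$ of $G$, and the first contains $\phi(G)$.

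Form the sum along $G'$ and $\phi(G)$, using $\phi$ to identify the ribbons. By Theorem~\ref{sum}, it bounds a Stein domain obtained by attaching $M\times[\frac12,1]$ along $M\times\{\frac12\}$ and $\phi(M)\times\{0\}$. This domain is $W_\phi$.

On the boundary we have removed $M\times\{\frac12\}$ and $\phi(M)\times\{0\}$. In the open book, the top of each page neighborhood is the bottom of the other. This cancels the reflection in the definition of the sum, so $\partial M$ is glued to $\phi(\partial M)$ by $\phi$.
\end{proof}

\subsection{The model}

Let $T^2=\R^2/\Z^2$, with coordinates $z=(p,q)$, and put $e_\theta=(\cos\theta,\sin\theta)$. We regard $T^2\times S^1$ as the space of oriented tangent directions of $T^2$, with the tight contact structure
\[
\xi=\ker(\cos\theta\,dq-\sin\theta\,dp).
\]
The fibers $\{z\}\times S^1$ are Legendrian, and so are the tangent lifts of curves in $T^2$. A diffeomorphism $f$ of $T^2$ lifts to a contactomorphism $\widehat f$, and a vector field lifts to a contact vector field. Put
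\[
A=\begin{pmatrix}1&1\\1&2\end{pmatrix},\qquad u=A\begin{pmatrix}1\\0\end{pmatrix}=\begin{pmatrix}1\\1\end{pmatrix},\qquad v=A\begin{pmatrix}0\\1\end{pmatrix}=\begin{pmatrix}1\\2\end{pmatrix}.
\]
Then $u,v$ is a positively oriented basis of $\Z^2$, with $Au=u+v$ and $Av=u+2v$.

The symmetric logarithm of $A$ is a positive multiple of $2A-3I$. Let $S=\kappa I+\log A$, where $\kappa$ is large. This matrix is positive definite and has positive entries. Its columns point in directions $\theta=\eta_0$ and $\theta=\frac\pi2-\eta_1$, where $\eta_0,\eta_1>0$ tend to zero as $\kappa\to\infty$. Let $Z$ be the region between the tori
\[
P_0=\{\theta=\eta_0\cos2\pi q\},\qquad P_1=\{\theta=\tfrac\pi2-\eta_1\cos2\pi p\}.
\]
The characteristic foliation of $P_0$ is nonsingular and has two closed leaves $q=\pm\frac14$, one attracting and one repelling. So $P_0$ is convex, divided by the circles $q=0$ and $q=\frac12$. In the same way $P_1$ is divided by $p=0$ and $p=\frac12$.

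Next we modify $A$ so that the origin becomes a source. Choose a nonincreasing function $k(r)$ which equals $\kappa$ near $r=0$, vanishes for $r\geq\frac1{10}$, and satisfies $|rk'(r)|\leq\varepsilon$ for a small $\varepsilon>0$. Let $h$ be the diffeomorphism of $T^2$ given by $h(z)=e^{k(|z|)}z$ for $|z|\leq\frac1{10}$ and by the identity elsewhere. Its derivative turns directions through angles of order $\varepsilon$. Put
\[
f=A\circ h,\qquad \phi=\widehat f.
\]
Near the origin $f=e^S$. The matrix $A$ maps the first quadrant onto the sector between $u$ and $v$. Hence $\phi(Z)\subset\Int Z$ once $\kappa$ is large and $\varepsilon$ is small, and we fix such a choice.

The closure of $Z\setminus\phi(Z)$ has two components $U_0$ and $U_1$, where $U_i$ is bounded by $P_i$ and $\phi(P_i)$. Gluing the two boundary tori of $U_i$ by $\phi$ gives a closed contact manifold $Y_i$. The fiber over the origin closes up to a Legendrian knot $\gamma_i\subset Y_i$.

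Let $a_0$ and $a_1$ be the tangent lifts of the closed geodesics through the origin in the directions $u$ and $v$. They are the images under $\phi$ of the tangent lifts of the circles $q=0$ and $p=0$, which lie just outside $Z$. Therefore $a_i\subset\Int U_i$. The Legendrian knots $a_i$ and $\gamma_i$ meet in one point, and the ribbon $F_i$ of $a_i\cup\gamma_i$ is a torus with one boundary component.

\begin{lemma}\label{book}
The surface $F_i$ is a page of an open book on $Y_i$ with monodromy $\delta\tau_{a_i}$, where $\delta$ is the right-handed boundary twist.
\end{lemma}

\begin{proof}
Replacing $k$ by $tk$, for $0\leq t\leq1$, deforms $Y_i$ together with the Legendrian graph $a_i\cup\gamma_i$. So we may assume that $f=A$. Then $Y_0$ and $Y_1$ are the quotients by $\widehat A$ of the two sectors of directions adjacent to the expanding eigenvector of $A$. The matrix
\begin{equation}\label{root}
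B=\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad B^2=A,\qquad Bu=v,
\end{equation}
exchanges these sectors. Its lift, composed with $(z,\theta)\mapsto(-z,\theta)$, is a coorientation preserving contactomorphism from $Y_0$ to $Y_1$ which matches the two graphs. It is therefore enough to consider $Y_0$.

We view $Y_0$ as $T^2\times[0,\frac\pi4]$ with its ends glued by $\widehat A$, so that $a_0=\{q=0,\ \theta=0\}$. Choose an interior point $o$ of the annulus $\{(p,\theta)\}$ with $p\neq0$. On the complement of $o$, choose a function $\psi$ with values in $\R/\Z$ such that
\begin{itemize}
\item $\psi=0$ on $\theta=0$, and $\psi=p$ on $\theta=\frac\pi4$;
\item $\psi=p\tan\theta$ near $p=0$;
\item $\psi$ is an angular coordinate near $o$.
\end{itemize}
Since $q\circ A^{-1}=q-p$, the function $q-\psi$ descends to the complement in $Y_0$ of the circle over $o$. Each level set is a graph over the punctured annulus with its two boundary circles glued together, so it is a punctured torus. It meets the boundary of a neighborhood of the circle over $o$ in a longitude. Thus the level sets form an open book.

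The level set $q=\psi$ contains $a_0\cup\gamma_0$. It is tangent to $\xi$ along $\gamma_0$. Along $a_0$, both it and $\xi$ are transverse to the torus $\theta=0$. So this page is isotopic to $F_0$, and it is oriented by $dp\wedge d\theta$.

The flow of $\partial_q$ is positively transverse to the pages and has trivial return map. To obtain the monodromy we must correct it in two places. When we cross the gluing torus in the direction of increasing $\theta$, the vector field changes from $(0,1)$ to $A(0,1)=(0,1)+u$. The difference is one turn along $a_0$ in the direction of increasing $p$, and this contributes $\tau_{a_0}$. Near the binding, $\psi$ increases by one along the oriented boundary of the page. So an orbit of $\partial_q$ is homologous there to the boundary of the page plus the positive meridian, and this contributes $\delta$.
\end{proof}

\subsection{A Stein filling of the sum along the sections}

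Let $V$ be the contact lift of the linear vector field $z\mapsto Sz$, defined over a neighborhood of the origin. Near the fiber over the origin, $\phi$ is the time one map of $V$. The contact Hamiltonian of $V$ is
\begin{equation}\label{ham}
H(z,\theta)=\det(e_\theta,Sz).
\end{equation}
The $\theta$--component of $V$ is $\det(e_\theta,Se_\theta)$, a positive multiple of
\[
\det(e_\theta,Ae_\theta)=\cos^2\theta+\sin\theta\cos\theta-\sin^2\theta .
\]
It is positive for the directions from $(1,0)$ to $u$, and negative for those from $v$ to $(0,1)$. So, near the fiber, $V$ is transverse to $P_0$ and $P_1$ and points into $Z$. Since $S$ is positive definite, $V$ is also transverse to the cylinders $|z|=\mathrm{const}$ and points away from the fiber.

Let $D$ be a very small round disk about the origin, and let $P=T^2\setminus\Int D$. Define $M$ to be the part of $Z$ lying over $P$, with its corners rounded transversely to $V$. Since $D\subset\Int f(D)$, we have $\phi(M)\subset\Int M$. The boundary of $M$ consists of the punctured tori $P_0$ and $P_1$, together with an annulus over $\partial D$ which we call the \emph{wall}.

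\begin{lemma}\label{handlebody}
The manifold $M$ is a contact handlebody.
\end{lemma}

\begin{proof}
By \eqref{ham} and the definition of $\eta_0$ and $\eta_1$, near the fiber $H$ vanishes on $P_0$ along $q=0$, and on $P_1$ along $p=0$. These are the dividing curves found above. So we may take the transverse contact vector fields of $P_0$ and $P_1$ to agree with $V$ near the fiber, and $D$ to be small enough that $\partial M$ is then convex.

On the wall, the dividing set consists of the points where $z$ is parallel to $S^{-1}e_\theta$. As $\theta$ increases from $\eta_0$ to $\frac\pi2-\eta_1$, this vector turns from the $p$--axis to the $q$--axis through the first quadrant. So the wall contains two dividing arcs. They project homeomorphically to the first and third quadrants of $\partial D$.

Let $c>0$ be small compared with the radius of $D$. The circles $q=-c$ and $p=-c$ meet $P$ in two disjoint arcs, which cut $P$ into a disk. The parts of $M$ lying over these arcs are disks which cut $M$ into a ball.

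The boundary of the first disk misses the dividing set of $P_0$. It meets the dividing set of $P_1$ once, at $p=\frac12$. It crosses the wall in two fiber segments, one over the fourth quadrant and one over the third. The first segment misses the dividing set and the second meets it once. This gives two points in all. The count for the other disk is symmetric. Since $M$ is tight, the lemma follows.
\end{proof}

The manifold $M$ is a basic slice with a Legendrian arc removed; compare the partial open book of a basic slice in \cite{HKM}. By Lemma~\ref{trace}, we now have a Stein filling $W_\phi$ of $Y_\phi$.

\begin{lemma}\label{boundary}
The contact manifold $Y_\phi$ is the sum of $Y_0$ and $Y_1$ along $\gamma_0$ and $\gamma_1$, both oriented by $V$. The torus $T$ along which the sum is formed is a union of closed orbits of $V$. It has one dividing curve in $\{H>0\}$ and one in $\{H<0\}$.
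\end{lemma}

\begin{proof}
Choose a round disk $D'$ containing $f(D)$ in its interior. Since $D$ is very small, we may assume that everything said about $V$ holds over $f(D')$. Let $D_i\subset P_i$ and $\mathcal A\subset\partial M$ be the parts lying over $D'$. Each $D_i$ is a disk with one dividing arc, and $\mathcal A$ is an annulus with two dividing arcs running from one boundary component to the other.

Follow the flow of $V$ for unit time, starting from these surfaces. In $Y_i$ this sweeps out an $S^1$--invariant solid torus $D_i\times S^1$. In $Y_\phi$ it sweeps out an $S^1$--invariant region $\mathcal A\times S^1$. The sets $Z\setminus\phi(Z)$ and $M\setminus\phi(M)$ differ only over $f(D)$, where they are covered by these flow lines, and both are glued by $\phi$. Hence
\[
Y_\phi=\bigl(Y_0\setminus D_0\times S^1\bigr)\cup\bigl(\mathcal A\times S^1\bigr)\cup\bigl(Y_1\setminus D_1\times S^1\bigr).
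\]

An $S^1$--invariant contact structure on such a product is determined up to isotopy by the dividing set of the base \cite{Gi}. So $D_i\times S^1$ is a standard neighborhood of $\gamma_i$, and $\mathcal A\times S^1$ is an invariant collar of a convex torus $T$. The orbits in $\{H=0\}$ are the Legendrian divides of $T$, and the dividing curves lie between them. The collar matches meridian with meridian and orbit with orbit, so this is the required sum.
\end{proof}

\subsection{The smooth type of the filling}\label{smooth}

We have $M\cong P\times I$, and $M\setminus\Int\phi(M)$ is a collar of $\partial M$. By sliding along the fibers and along the rays from the origin, we isotope $\phi$ to the product of the identity of $I$ with the diffeomorphism of $P$ induced by $A$. The mapping torus of the latter is the exterior $E$ of the figure eight knot, and the meridian of the knot is the suspension of a point of $\partial P$ on an eigenline. Therefore
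\[
W_\phi\cong E\times I.
\]
Under this diffeomorphism $T$ becomes $\partial E\times\{\frac12\}$, and the orbits of $V$ on $T$ become meridians.

We will need the fundamental group. The geodesics in the directions $u$ and $v$ restrict to arcs in $P$, which we also call $u$ and $v$. They leave $\partial D$ in the first quadrant and return to it in the third. Let $l$ and $r$ be the arcs of $\partial D$ which run from the third quadrant to the first, through the second and fourth quadrants respectively. Thus $l$ passes the puncture on the left and $r$ passes it on the right.

Collapse $l$, together with the first and third quadrants of $\partial D$, to a base point. Then $\pi_1(P)$ is free on $u$ and $v$, and $r$ is a boundary loop. The straight arc in the direction $u+v$ is the diagonal of the lattice parallelogram spanned by $u$ and $v$, so it is homotopic both to $uv$ and to $vru$. Similarly the straight arc in the direction $u+2v$ is homotopic to $uv^2$. Let $m$ be an orbit of $V$ on $T$. With a suitable orientation of $m$, we obtain
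\begin{equation}\label{group}
\pi_1(W_\phi)=\langle\, u,v,m\mid m^{-1}um=uv,\ \ m^{-1}vm=uv^2\,\rangle,
\end{equation}
and in this group
\begin{equation}\label{peripheral}
vru=uv,\qquad mr=rm.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
{\bf Step I: The last handle.} By Lemma~\ref{boundary}, the knots $a_0$ and $a_1$ leave two Legendrian arcs in $Y_\phi$, one on each side of $T$. Each arc has one end on each dividing curve of $T$. After rotating one side along the orbits of $V$, we may assume that the ends match.

We may also slide each end of $a_1$ any whole number of times around its dividing curve. This replaces $a_1\cup\gamma_1$ by a Legendrian graph $b_1\cup\gamma_1$ with the same ribbon $F_1$. The identification of the ribbons of $\gamma_0$ and $\gamma_1$ then extends to a diffeomorphism $g\colon F_0\to F_1$ with $g(a_0)=b_1$. Let $J\subset Y_\phi$ be the Legendrian knot formed by $a_0$ and $b_1$. By Theorem~\ref{sum}, Legendrian surgery on $J$ gives the sum of $Y_0$ and $Y_1$ along $g$.

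We compute the class of $J$ in \eqref{group}. At the point $z=tw$ of the tangent lift of a line in the direction $w$, formula \eqref{ham} shows that $H$ has the sign of $t\det(w,Aw)$. Now $\det(u,Au)=1$ and $\det(v,Av)=-1$. So the region $H>0$ contains the incoming end of $a_1$ and the outgoing end of $a_0$, and the region $H<0$ contains the other two ends.

Over $\partial D$, the region $H>0$ contains the second quadrant and misses the fourth, and the region $H<0$ does the opposite. So $J$ follows $v$, passes the puncture along $l$, follows $u$, and passes the puncture along $r$. At each passage it may also wind around $m$. Its class is therefore
\[
v\,m^i\,u\,r\,m^j ,
\]
and by sliding we can realize any integers $i$ and $j$. If no sliding is done, the windings at the two passages cancel and $i+j=0$. In general, then, $b_1$ is obtained from $a_1$ by $\tau_{\gamma_1}^{\pm(i+j)}$. We choose $i=-1$ and $j=0$, so that
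\begin{equation}\label{word}
J=v\,m^{-1}u\,r .
\end{equation}

With this choice the curves $a=a_0$ and $b=g^{-1}(a_1)$ in $F_0$ meet transversely in one point. In particular $\delta=(\tau_a\tau_b)^6$. By Lemma~\ref{book}, the sum along $g$ is the open book with page $F_0$ and monodromy
\[
\delta\tau_a\cdot\delta\tau_b=(\tau_a\tau_b)^{13}.
\]
This is the $13$--fold cyclic branched cover of the right-handed trefoil, which is $\Sigma(2,3,13)$ with its standard orientation.

Let $W$ be the result of attaching a Stein $2$--handle to $W_\phi$ along $J$. It is a Stein domain with boundary $\Sigma(2,3,13)$.

\smallskip
{\bf Step II: $W$ is contractible.} By \eqref{group} and \eqref{peripheral}, the word \eqref{word} equals $v\cdot uv\cdot r\,m^{-1}$. Since $r=v^{-1}uvu^{-1}$, in $\pi_1(W)$ we have
\[
m=wu^{-1},\qquad\text{where } w=vu^2v .
\]
The two relations in \eqref{group} become
\[
uwu^{-1}=wv,\qquad vwu^{-1}=wv^2 .
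\]
Substituting $wu^{-1}=u^{-1}wv$ from the first into the second gives $vu^{-1}w=wv$, which reduces to $vu^2=u^3v$. Then $w=u^3v^2$, and the first relation reduces to $uv^2=v^3u$. Thus
\[
\pi_1(W)=\langle\, u,v\mid vu^2v^{-1}=u^3,\ \ uv^2u^{-1}=v^3\,\rangle .
\]

This is a classical presentation of the trivial group \cite{CF}, and we recall the argument. The first relation gives $v^2u^4v^{-2}=u^9$ and $v^3u^8v^{-3}=u^{27}$. Using the second,
\[
u^{27}=v^3u^8v^{-3}=u\,(v^2u^8v^{-2})\,u^{-1}=u^{18}.
\]
So $u^9=1$, and its conjugate $u^4$ is trivial as well. Hence $u=1$, and then $v=1$.

The manifold $W$ is therefore simply connected. It has the homotopy type of a $2$--complex, and $\chi(W)=\chi(W_\phi)+1=1$. It follows that $W$ is contractible.

\smallskip
{\bf Step III: $W$ embeds in $S^4$.} We do not know that the double of $W$ is standard, so we use a twisted double. Let $\rho$ be the diffeomorphism of $Y_\phi$ given by a Dehn twist along $T$ in the direction of the longitude $r$. The knot $J$ crosses $T$ twice, in opposite directions. For one choice of the sign of the twist, the class of $\rho(J)$ in $\pi_1(W_\phi)$ is
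\[
v\,r\,m^{-1}u\,r\,r^{-1}=v\,r\,u\,v\,m^{-1}=uv^2m^{-1}=m^{-1}v .
\]
This is conjugate to $vm^{-1}=u^{-1}(uv)m^{-1}=u^{-1}m^{-1}u$. So $\rho(J)$ is freely homotopic in $W_\phi$ to a meridian of the figure eight knot $K$.

Let $C$ be the $2$--handle cobordism from $Y_\phi$ to $\partial W$, so that $W=W_\phi\cup C$. Consider the closed manifold
\[
X=W_\phi\cup C\cup(-C)\cup_\rho(-W_\phi),
\]
which contains $W$. The double $C\cup(-C)$ is obtained from $Y_\phi\times I$ by surgery on the circle $J\times\{\frac12\}$. Hence $X$ is obtained from $W_\phi\cup_\rho(-W_\phi)$ by surgery on $J$.

By Section~\ref{smooth}, $W_\phi=E\times I$, and we may isotope $\rho$ to be supported in $E\times\{1\}$. This identifies $W_\phi\cup_\rho(-W_\phi)$ with the manifold $X_K$ of \eqref{roll}. In the second copy of $W_\phi$ the circle $J$ appears as $\rho(J)$, so it is homotopic to a meridian. Homotopic circles in a $4$--manifold are isotopic. The figure eight knot has unknotting number one, so Theorem~\ref{gluck} gives $X\cong S^4$.

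\smallskip
{\bf Step IV: The pseudoconvex embedding.} Remove a point of $S^4\setminus W$, and reflect if necessary. We obtain an orientation preserving embedding of $W$ in $\C^2$. Since $W$ is contractible, any two almost complex structures inducing its orientation are homotopic. By Theorem~\ref{embed}, the embedding is isotopic to one whose image is a Stein domain.

The contact structure on $\partial W$ is tight, so it is one of the two conjugate structures found in \cite{MT18}. The conjugate Stein structure on $W$ fills the other one.
\end{proof}

\section{Proof of Theorem~\ref{main1}}

The filling comes from a free quotient of the Liouville domain of Geiges and Mitsumatsu \cite{Ge,Mi}. Let $B$ be the matrix in \eqref{root}, and put $\omega=\frac{1+\sqrt5}{2}$. Choose linear coordinates $x,y$ on $\R^2$ such that $B(x,y)=(\omega x,-\omega^{-1}y)$ and $\partial_x$ points into the first quadrant. On $T^2\times\R\times[-1,1]$, with coordinates $(z,t,s)$, consider the $1$--form
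\[
\lambda=e^{-t}dx+s\,e^{t}dy .
\]
Then $(d\lambda)^2=-2\,dt\wedge dx\wedge ds\wedge dy$, so $d\lambda$ is symplectic. The Liouville vector field is $-\partial_t+2s\,\partial_s$, and it points outward along $s=\pm1$. The form $\lambda$ is invariant under
\[
(z,t,s)\longmapsto(Bz,\ t+\log\omega,\ -s).
\]
So the quotient $N$ by this map is a compact Liouville domain.

The boundary of $N$ is connected. It is the quotient of $T^2\times\R$ by the map $(z,t)\mapsto(Az,t+2\log\omega)$, with the contact form $e^{-t}dx+e^tdy$. Send $(z,t)$ to the direction $\partial_x-e^{-2t}\partial_y$ at $z$. This identifies $\partial N$ with one of the contact manifolds $Y_i$, in the linear case $f=A$ considered in the proof of Lemma~\ref{book}.

Attach a Weinstein $2$--handle to $N$ along $\gamma_i$, and call the resulting Liouville domain $W'$. By Lemma~\ref{book}, the knot $\gamma_i$ lies on a page, its contact framing is the page framing, and it meets $a_i$ once. So $\partial W'$ is the open book with monodromy
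\[
\delta\tau_{a_i}\tau_{\gamma_i}=(\tau_{a_i}\tau_{\gamma_i})^7,
\]
which is $\Sigma(2,3,7)$.

The domain $N$ retracts onto the mapping torus of $B$. We have $\det(B-I)=-1$, and $B$ acts on $H_2(T^2)$ by $-1$. So $N$ has the rational homology of a circle, and $H_1(N)=\Z$. The knot $\gamma_i$ represents twice a generator. Hence $W'$ is a rational homology ball with $H_1(W')=\Z/2$.

Its boundary carries one of the two tight contact structures on $\Sigma(2,3,7)$. Changing the sign of the Liouville form gives a filling of the other. \qed

\end{document}
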